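\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,mathrsfs,a4wide,hyperref}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\renewcommand{\k}{\mathbf{k}}
\renewcommand{\d}{\partial}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sB}{\mathscr{B}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\p}{\mathbf{p}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Perf}{Perf}

\title{Fukaya categories of singular plumbings and fission algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A singular plumbing is a Weinstein $4$-manifold whose skeleton is a union of closed surfaces with conical singularities. We compute its Chekanov-Eliashberg DG-algebra explicitly when the singularities are cones on arbitrary positive braid closures, extending the theorem of Etg\"u and Lekili for nodes. This covers all compact curves in holomorphic symplectic surfaces, and it realises all of Boalch's fission algebras. Outside the Dynkin case, the resulting algebras are concentrated in degree zero, flat in the bulk parameters and $2$-Calabi-Yau. We also prove a splitting theorem for any Weinstein $4$-manifold whose cocores have no wrapped Floer cohomology in positive degrees: away from characteristics $2,3,5$, all cohomology in negative degrees comes from direct factors equivalent to the categories of ADE plumbings.
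\end{abstract}

\maketitle

\section{Introduction}

Etg\"u and Lekili \cite{EL} identified the Chekanov-Eliashberg DG-algebra of a plumbing of cotangent bundles of surfaces with a derived version of the multiplicative preprojective algebra of Crawley-Boevey and Shaw \cite{CBS}. By \cite{BEE,CDGG}, this determines the wrapped Fukaya category. The skeleton of such a plumbing is a nodal curve. Karabas and Lee \cite{KL} extended the computation to all dimensions, still for transverse double points, and Lekili \cite{Le} recently treated the three Kodaira fibres which are not nodal.

In this paper we remove the restriction on the singularities. Let $K_p\subset S^3$ be a finite collection of oriented Legendrian links with Maslov potentials. We call their components \emph{branches}, and we label the branches by a finite set $I$, using every label. For $v\in I$, let $\Sigma_v$ be a connected oriented surface of genus $g_v$ whose boundary circles are the branches labelled $v$. The \emph{singular plumbing} $X$ is obtained from one $4$-ball for each $p$ by attaching the disk bundles $D^*\Sigma_v$ along the branches. We assume that it is connected.

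Cutting each $\Sigma_v$ into bands and a single disk presents $X$ as Legendrian surgery on a link $L=\bigcup_v L_v$ in a connected sum of copies of $S^1\times S^2$. Fix a field $\K$ and put $\k=\bigoplus_{v\in I}\K e_v$. We write $\sB=CE^*(L)$ for the cohomologically graded DG-algebra over $\k$ of \cite{EN,EL}. It has a non-central invertible generator $t_v$ for each component, whose sign we normalise in Section \ref{s2}. Words are read from left to right as in \cite{EN}, so our algebras are opposite to those of \cite{EL}.

We call $X$ a \emph{braid plumbing} if each $K_p$ is the rainbow closure of a positive braid word $\beta_p$. Ordinary plumbings are the case $\beta_p=\sigma_1^2$. To a braid plumbing we attach a DG-algebra $\sL$ as follows.

Let $\beta=\sigma_{i_1}\cdots\sigma_{i_\ell}$ be one of the $\beta_p$, and number the positions at either end of the braid $1,\dots,n$ from the top. The $j$-th crossing gives a generator $z_j=e_uz_je_v$, where $u$ and $v$ are the labels of the strands in position $i_j$ just before and just after it. Let $B_i(z)$ be the identity matrix with the block $\left(\begin{smallmatrix}z&1\\1&0\end{smallmatrix}\right)$ inserted in rows and columns $i,i+1$; here $1$ always stands for the appropriate idempotent. Put
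\[ B=B_{i_1}(z_1)\cdots B_{i_\ell}(z_\ell). \]
Each branch $b$ gives an invertible generator $\mu_b$ at its label. \emph{Mark} one of the positions lying on $b$, and let $y_i=\mu_b$ if $i$ is the marked position of $b$, and $y_i=1$ if $i$ is unmarked. Perform Gaussian elimination on $B$ with the $y_i$ as pivots:
\[ M^{(1)}=B,\qquad M^{(k+1)}_{ij}=M^{(k)}_{ij}-M^{(k)}_{ik}\,y_k^{-1}M^{(k)}_{kj}\quad (i,j>k). \]
The \emph{derived fission algebra} $\sL$ is freely generated over $\k$, in degree $0$, by the $z_j$ and $\mu_b^{\pm}$ of all the braids and by invertible elements $t_v,\alpha_{v,i},\alpha'_{v,i}$ $(1\le i\le g_v)$ at each $v$. In degree $-1$ it has a generator $\xi_k$ for each position of each braid and a generator $\tau_v$ for each $v$, with
\[ \d\xi_k=M^{(k)}_{kk}-y_k,\qquad \d\tau_v=\Phi_v-t_v,\qquad
\Phi_v=\prod_{b\text{ labelled }v}\mu_b\ \prod_{i=1}^{g_v}[\alpha_{v,i},\alpha'_{v,i}]. \]
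The branches are taken in a fixed order, and $[x,y]=xyx^{-1}y^{-1}$. For bulk parameters $q\in(\K^\times)^I$, a superscript $q$ denotes the specialisation $t_v=q_ve_v$. We put $\Lambda^q=H^0(\sL^q)$.

Our main result is the following.

\begin{thm}\label{main}
\textup{(i)} For every braid plumbing, $\sB$ is quasi-isomorphic to $\sL$, and $\sB^q$ is quasi-isomorphic to $\sL^q$ for every $q$.

\textup{(ii)} Let $C$ be a compact connected reduced curve in a complex surface with a holomorphic symplectic form $\Omega$. Then $C$ has arbitrarily small neighbourhoods which are braid plumbings for $\operatorname{Re}\Omega$. Here $I$ is the set of components of $C$, the $g_v$ are their geometric genera, and the closure of $\beta_p$ is the link of the singular point $p$.

\textup{(iii)} The fission algebra of any connected coloured quiver, in the sense of Boalch \cite[Sec.~12]{Bo}, is the algebra $\Lambda^q$ of a braid plumbing.
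\end{thm}

For arbitrary links $K_p$, Prop.~\ref{glue} expresses $\sB$ in the same way in terms of the DG-algebras of the $K_p$.

Next we determine the cohomology. Let $n_v$ and $b_v$ be the total numbers of strands and branches labelled $v$. Let $m_v$ be the number of crossings of two strands labelled $v$, and for $u\ne v$ let $2m_{uv}$ be the number of crossings between the labels $u$ and $v$. Define a symmetric form on $\Z^I=\bigoplus\Z\eps_v$ by
\[ (\eps_u,\eps_v)=-m_{uv},\qquad (\eps_v,\eps_v)=2-2\gamma_v,\qquad \gamma_v=g_v+\tfrac12(m_v-n_v+b_v)\in\Z_{\ge0}. \]
Let $\Gamma$ be the graph without loops which has $m_{uv}$ edges between $u$ and $v$. We say that $X$ is \emph{Dynkin} if $\Gamma$ is an ADE diagram and all $\gamma_v$ vanish. For a curve, $\gamma_v$ is the arithmetic genus of $C_v$ and $m_{uv}=C_u\cdot C_v$.

\begin{thm}\label{vanish}
Let $X$ be a braid plumbing which is not Dynkin, with $\Gamma$ connected. Define $\sL^q$ over any commutative ring $R$, with any $q\in(R^\times)^I$. Then $\sL^q\to\Lambda^q$ is a quasi-isomorphism and $\Lambda^q$ is flat over $R$. If $R$ is a field, then $\Lambda^q$ is $2$-Calabi-Yau. In particular, the fission algebra of every connected non-Dynkin coloured quiver is $2$-Calabi-Yau.
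\end{thm}

The plumbings $X_\Delta$ of $T^*S^2$'s along ADE diagrams $\Delta$ have to be excluded, since their cocores have wrapped Floer cohomology in negative degrees (cf.\ \cite{EL}). Our last theorem says that they are the only source of such cohomology, whatever the skeleton. We write $\mathcal W$ for the split-closed derived wrapped Fukaya category, without bulk deformation.

\begin{thm}\label{split}
Let $\K$ be algebraically closed of characteristic other than $2,3,5$. Let $X$ be any Weinstein $4$-manifold with $c_1(X)=0$, and suppose that its cocores $C_v$ are graded so that $HW^i(C_u,C_v)=0$ for all $i>0$. Then
\[ \mathcal W(X)\simeq\Perf(\Lambda_0)\times\mathcal W(X_{\Delta_1})\times\dots\times\mathcal W(X_{\Delta_r}), \]
where $r\ge0$, the $\Delta_i$ are ADE diagrams, and $\Lambda_0$ is a (possibly zero) $2$-Calabi-Yau algebra concentrated in degree $0$.
\end{thm}

\begin{rmk}
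For nodes and $g_v=0$, the conclusions of Thm.~\ref{vanish} were conjectured by Kaplan and Schedler \cite{KS}, who proved them for graphs containing a cycle. Lekili \cite{Le} proved concentration in degree zero for Kodaira fibres by an index computation. The Calabi-Yau property of the nodal DG-algebra was established in \cite{BCS}. Casals and Simons \cite{CS} proved a vanishing theorem for the DG-algebra of a single rainbow closure, before handles are attached. The existence of a gluing formula like Prop.~\ref{glue} is predicted by \cite{GPS,AE}; we derive it directly from a diagram.
\end{rmk}

\begin{example}\label{node}
For $\beta=\sigma_1^2$ we have $B=\left(\begin{smallmatrix}1+z_1z_2&z_1\\z_2&1\end{smallmatrix}\right)$, with pivots $1+z_1z_2$ and $(1+z_2z_1)^{-1}$. Thus for an ordinary plumbing $\Lambda^q$ is the multiplicative preprojective algebra, as in \cite{EL}.
\end{example}

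\begin{example}
Take a rational curve with one singularity $y^2=x^\ell$, where $\ell$ is odd, so that $\beta=\sigma_1^\ell$. Write $\langle z_1,\dots,z_\ell\rangle=B_{11}$ for Euler's continuant. Then $\Lambda^q$ is generated by $z_1,\dots,z_\ell$ subject to
\[ \langle z_1,\dots,z_\ell\rangle=1,\qquad \langle z_\ell,\dots,z_1\rangle=-q^{-1}. \]
For $\ell=3$ this is the algebra of the cuspidal fibre in \cite{Le}, after changing the signs of the $z_j$ and reparametrising $q$.
\end{example}

Section \ref{s2} treats arbitrary singular plumbings, and Section \ref{s3} proves Thm.~\ref{main}. In Section \ref{s4} we show that cohomology in negative degrees forces the existence of a finite dimensional projective module, and we rule this out using representations which satisfy the relations up to rank one. Section \ref{s5} proves Thm.~\ref{split}.

\section{Legendrian DG-algebra of a singular plumbing}\label{s2}

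\subsection{A Legendrian surgery presentation}\label{present}

A $1$-handle which carries no strand of $L$ contributes no generators to $CE^*(L)$. We may therefore join the balls by such handles, and regard $K=\bigsqcup K_p$ as a split link in $\mathbb R^3$. Each band of $\Sigma_v$ gives a Weinstein $1$-handle attached at two points of $K$, its \emph{feet}. The link $L$ is the oriented Legendrian connected sum of $K$ with itself through these handles.

Let $b_1,\dots,b_r$ be the branches labelled $v$. We use one band from $b_1$ to each of $b_2,\dots,b_r$, and $g_v$ interlaced pairs of bands with all their feet on $b_1$. The base point of $L_v$ also lies on $b_1$.

By Reidemeister I moves, arrange that one foot of each band is at a left cusp and the other is at a right cusp, both with Maslov potentials $1$ (above) and $0$ (below). By Reidemeister II moves, put the front in plat position, with the left feet and the right feet in the same vertical order. Now remove a small ball around each foot and run the two strands of its cusp into the wall on that side. The result is a front for $L$ in Gompf standard form, with two strands through each handle. The Maslov potential of $K$ extends to $L$, and this fixes the grading.

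\subsection{Computation of $CE^*(L)$}

Let $\mathscr A(K)$ be the DG-algebra of $K$ over $\k$, with a non-central base point variable $\mu_b$ on each branch. As in \cite{EN}, a base point $s$ contributes $s^{-1}$ to a disk whose boundary passes it in the direction of the orientation, and $s$ otherwise.

We also need this algebra with several base points on a branch. It is invariant under Legendrian isotopy and under sliding the base points, up to stable tame isomorphisms fixing the base point variables. Adjacent base points have the same effect as a single one carrying their product. See \cite[Sec.~2]{NR} and \cite[Sec.~2]{NRSSZ}.

We use twice that a quasi-isomorphism remains one after taking free products, and after adjoining finitely many free generators with a triangular differential. For the first operation filter by word length, and for the second give the new generators weights which the differential lowers. The graded pieces are sums of tensor products over $\K$, so the K\"unneth formula applies.

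\begin{prop}\label{glue}
For every singular plumbing, after replacing each $t_v$ by $\pm t_v$, the DG-algebra $\sB$ is quasi-isomorphic to
\[ \mathscr A(K)\langle\alpha_{v,i}^\pm,\alpha_{v,i}'^{\pm},t_v^\pm,\tau_v\rangle,\qquad \d\tau_v=\Phi_v-t_v. \]
The same holds after specialising $t_v$ to $q_v$ on both sides.
\end{prop}

\begin{proof}
Every step below applies equally after specialisation.

The two strands through a handle $h$ lie on the same component of $L$, and the internal generator $c^0_{12}$ has degree $0$. By \cite[Sec.~2.1]{EL}, the internal DG-algebra of $h$ maps quasi-isomorphically to $\K[x_h^{\pm}]$, with $c^0_{12}\mapsto x_h$. We make this replacement for every $h$.

Compare the resolved diagram of $L$ with the resolved plat diagram of $K$. The half twist at the right end of $h$ replaces the crossing of a right cusp, so the two diagrams have the same crossings and degrees. The outer side of every cusp of a plat is the unbounded region. Hence the disks also correspond. A disk passing an opened left cusp acquires a corner at $c^0_{12}$ with sign $+1$, and the loop at an opened right cusp acquires such a corner with sign $-1$ \cite[Sec.~2.4]{EN}. We have therefore obtained the DG-algebra of $K$ with the base points $t_v$ and with base points $x_h^{-1}$ and $-x_h$ at the two feet of each $h$.

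Undo the isotopy of Section \ref{present} and collect the base points on each branch. For $j\ge2$, the variable $\mu_{b_j}$ is one of the band variables, up to sign and inversion. Name the remaining band variables $\alpha_{v,i},\alpha'_{v,i}$. We are free to order the feet along $b_1$ so that
\[ \mu_{b_1}=\pm\,t_v\Big(\prod_i[\alpha_{v,i},\alpha'_{v,i}]\Big)^{-1}\mu_{b_r}^{-1}\cdots\mu_{b_2}^{-1}. \]
After absorbing the sign in $t_v$, this reads $\Phi_v=t_v$. Thus $\sB$ is quasi-isomorphic to the quotient of the algebra in the statement by all $\tau_v$ and $\Phi_v-t_v$.

It remains to see that this quotient map is a quasi-isomorphism. Replace the generators $\mu_{b_1},\tau_v$ by $u=t_v^{-1}\Phi_v$ and $\tau=t_v^{-1}\tau_v$. It suffices to show that $\K\langle u^\pm,\tau\rangle$, with $\d\tau=u-1$, is quasi-isomorphic to $\K$. This complex is the bar complex of the ideal $(u-1)\subset\K[u^\pm]$, so its cohomology in degree $-i$ is $\operatorname{Tor}_{i+1}^{\K[u^\pm]}(\K,\K)$, as required.
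\end{proof}

\section{Braid plumbings}\label{s3}

\subsection{Computation of $\sB$}

The front of the rainbow closure of $\beta$ has the braid on its lower $n$ strands, with potential $0$, and $n$ parallel strands above, with potential $1$. The cusps are nested, and the $k$-th from the inside meets position $k$. The generators are the crossings $z_j$, of degree $0$, and the right cusps $\xi_k$, of degree $-1$.

\begin{proof}[Proof of Thm.~\ref{main}(i)]
Put a base point with value $-y_k$ on the loop of the $k$-th right cusp. This is equivalent to one base point $\pm\mu_b$ on each branch, and these signs are again absorbed in $t_v$.

The disks with positive corner at $\xi_k$ are enumerated in \cite{Ka} and \cite[Sec.~3.2]{GSW}. One is the loop, which contributes $-y_k$. The boundary of any other runs to the $k$-th left cusp and crosses the braid from left to right, along a path counted by an entry of $B$. If it arrives at a position $j<k$, it goes round the $j$-th loop, which contributes $-y_j^{-1}$, returns to the $j$-th left cusp and crosses again. It ends on arriving at $k$, and between two arrivals at the same position there must be an arrival at a larger one. These are exactly the terms in the expansion of $M^{(k)}_{kk}$.

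All orientation signs at crossings of odd degree are $+1$. Only the top quadrant of each $z_j$ occurs as a corner, so its sign can be absorbed in $z_j$. Thus $\d\xi_k=M^{(k)}_{kk}-y_k$, and Prop.~\ref{glue} gives the result.
\end{proof}

\subsection{Neighbourhoods of curves}

The fronts which appear here are the Stokes fronts used in \cite{STWZ}. If $C$ is smooth, we treat one of its points as singular, with the empty word on one strand.

\begin{proof}[Proof of Thm.~\ref{main}(ii)]
Choose holomorphic coordinates at a singular point with $\Omega=dy\wedge dx$ and with $\{x=0\}$ not tangent to $C$. The sheets of $C$ are Puiseux series $y=\eta_i(x)$, $1\le i\le n$, of order at least $1$. Put $f_i=\int_0^x\eta_i\,dx$. Identify $(\mathbb C^2,\operatorname{Re}\Omega)$ with $T^*\mathbb R^2$ using $\operatorname{Re}(y\,dx)$. The sheets are then the graphs of $d\operatorname{Re}f_i$.

We first make $C$ conical along an annulus. Fix a smooth non-decreasing function $\rho_0$, equal to $1$ on $[\frac12,2]$ and to the identity outside $[\frac14,4]$. Let $\rho(r)$ be any convex combination of $r$ and $\varepsilon\rho_0(r/\varepsilon)$, and replace $f_i(re^{i\theta})$ by $(r/\rho)^2f_i(\rho e^{i\theta})$. The difference $w$ of two such functions satisfies
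\[ \d_\theta w=i\kappa w,\qquad r\d_rw=\big(2+(\kappa-2)r\rho'/\rho\big)w, \]
where $\kappa$ tends to the order of $f_i-f_j$, which is at least $2$, as $\rho\to0$. The function $r\rho'/\rho$ is non-negative and bounded independently of $\varepsilon$. For small $\varepsilon$ the two derivatives are therefore independent over $\mathbb R$, and $\operatorname{Re}w$ has no critical points. So the graphs stay disjoint. We obtain a compactly supported exact Lagrangian isotopy of the smooth part of $C$, which extends to a Hamiltonian isotopy supported near the singular point.

After this isotopy, the sheets over $\varepsilon/2\le r\le2\varepsilon$ are the graphs of $d(r^2h_i)$, where $h_i(\theta)=\varepsilon^{-2}\operatorname{Re}f_i(\varepsilon e^{i\theta})$. They are tangent to the radial Liouville field. Take a small star-shaped ball whose boundary meets $C$ only inside $\{r=\varepsilon\}$. Doing this at every singular point leaves a smooth Lagrangian with Legendrian boundary. By Weinstein's neighbourhood theorem, the union of the balls with a thin neighbourhood of this Lagrangian is a singular plumbing.

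It remains to identify the link. The hypersurface $\{r=\varepsilon\}$ is contactomorphic to $J^1S^1$, and radial projection embeds it in $S^3$ with the standard unknot as zero section. So the link is the satellite of the unknot whose pattern has front $\{h_i\}$. We deform this front through real parts of complex functions whose pairwise differences are non-zero and have strictly increasing argument. Such fronts have no tangencies, so this is a Legendrian isotopy.

First interpolate linearly from $f_i$ to $x\eta_i$; the leading terms of the differences change only by positive factors. Then pass to $e^{i\psi(\theta)}\eta_i(\varepsilon e^{i\chi(\theta)})$, and deform the increasing degree one maps $\chi,\psi$ until $\chi$ makes its turn on one half of the circle and $\psi$ on the other. Generically there are no crossings near the two junctions. On the first half we see the front $\{\operatorname{Re}\eta_i\}$, which is a positive word $\beta_p$ for the braid of the singularity. On the second half $n$ distinct points rotate rigidly, and each pair crosses once in each half turn, so we see a full twist. The satellite of the unknot with pattern $\beta_p$ times a full twist is the rainbow closure of $\beta_p$ \cite[Sec.~2.2]{CN}.
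\end{proof}

The number of crossings among a set of branches is the order of their discriminant, which is $2\delta+n-b$ if they have $n$ sheets, $b$ branches and delta invariant $\delta$. This gives the values of $\gamma_v$ and $m_{uv}$ stated in the introduction.

\subsection{Coloured quivers}

We recall the definition from \cite[Sec.~12]{Bo}; see also \cite[Sec.~3]{FF}. A coloured quiver is a union of complete multipartite graphs, one for each colour $p$, each with its vertices ordered so that the parts are intervals. For a given colour, let $V_+$ and $V_-$ be the upper and lower unitriangular matrices with a free generator in entry $(i,j)$ when $i,j$ lie in different parts, and zero in the other off-diagonal entries. One adjoins a factorisation $V_+V_-=U_-DU_+$ with $U_\pm$ unitriangular and $D$ invertible diagonal. (We have reversed Boalch's order of the vertices.) The fission algebra is obtained by setting the product, over the colours, of the entries of $D$ at $v$ equal to $q_v$.

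\begin{proof}[Proof of Thm.~\ref{main}(iii)]
Let $w$ be the permutation which reverses the order of the parts and keeps the order within each. Let $\beta_p$ be a reduced word for $w$ followed by the same word backwards, with the strands labelled by the vertices. Take all $g_v=0$.

The matrix $B_i(z)$ is an upper elementary matrix times a transposition, and also a transposition times a lower elementary matrix. Use the first form in the first half of $\beta_p$ and the second form in the second half, and move the transpositions to the middle, where they cancel. Then $B$ is a product of upper elementary matrices, one for each pair of vertices in different parts, times a similar product of lower ones. After a triangular change of generators, $B=V_+V_-$. The braid is pure, so every position is marked. The relations $\d\xi_k=0$ say exactly that $B=U_-DU_+$ with $D=\operatorname{diag}(\mu_b)$.
\end{proof}

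\section{Cohomology of derived fission algebras}\label{s4}

\subsection{Finite dimensional projective modules}

Let $A$ be a DG-algebra over $\K$ in degrees $\le0$, and let $\Lambda=H^0(A)$. Suppose that $\Lambda\otimes^{\mathbf L}_A\Lambda$ is represented by a complex $P=(P_2\to P_1\to P_0)$ of finitely generated projective bimodules. For a $\Lambda$-bimodule $N$, write $H_i(N)$ and $H^i(N)$ for the homology of $N\otimes_{\Lambda^e}P$ and $\Hom_{\Lambda^e}(P,N)$. Write $Z(N)$ for the set of elements of $N$ which commute with $\Lambda$.

Let $J$ be the kernel of $A\to\Lambda$. If the top cohomology of $J$ is in degree $-j$, then it is also the top cohomology of $J\otimes^{\mathbf L}_A\Lambda$. The triangle $J\otimes^{\mathbf L}_A\Lambda\to\Lambda\to P$ therefore shows that
\begin{equation}\label{top}
H_0(P)=\Lambda,\qquad H_1(P)=0,\qquad H_2(P)=0\iff H^{<0}(A)=0.
\end{equation}
In particular $P$ splits as a complex of right modules. So for a left module $M$, the complex $P\otimes_\Lambda M$ has homology $M$, $0$, $G(M)$ in degrees $0,1,2$, where $G$ is an exact functor.

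\begin{lem}\label{proj}
Suppose that $H_2(N)\cong Z(N)$ naturally in $N$. If $H^{<0}(A)\ne0$, then there is a finite dimensional simple module $S$ whose dual $S^*$ embeds in the right module $\Lambda$. Every such $S$ is a quotient of a finite dimensional module $\Lambda e$ with $e^2=e$.
\end{lem}

\begin{proof}
We have $G(M)=H_2(M\otimes_\K\Lambda)\cong Z(M\otimes_\K\Lambda)$. If $\sum x_i\otimes a_i$ is central and the $a_i$ are linearly independent, then the $x_i$ span a submodule of $M$. Hence $G(M)$ is the union of the $G(U)$ over the finite dimensional submodules $U\subset M$. By \eqref{top}, $G(\Lambda)\ne0$. By exactness, $G(S)\ne0$ for some finite dimensional simple $S$. This is the first claim, because $G(S)=\Hom_{\Lambda^{op}}(S^*,\Lambda)$.

For any such $S$, choose $0\ne s\in S$. The map $a\mapsto as$ induces a surjection $G(\Lambda)\to G(S)$. So it is non-zero, hence surjective, on some finite dimensional left ideal $U$. Choose $u\in U$ with $us=s$. The positive powers of $u$ span a finite dimensional algebra inside $U$, and this algebra contains an idempotent $e$ with $es=s$. Then $\Lambda e\subset U$ maps onto $S$.
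\end{proof}

We shall combine this with a standard criterion of Vinberg.

\begin{lem}\label{vin}
Consider an even symmetric form with $(\eps_v,\eps_v)\le2$ and $(\eps_u,\eps_v)\le0$ for $u\ne v$, whose graph is connected and possibly infinite. Suppose that a finitely supported vector $\p\ge0$ has $(\p,\p)>0$ and $(\p,\eps_v)\ge0$ for all $v$. Then the form is that of an ADE diagram.
\end{lem}

\begin{proof}
A vertex outside the support of $\p$ and adjacent to it would have $(\p,\eps_v)<0$. So all $p_v>0$ and the graph is finite. The form is positive definite because
\[ (x,x)=\sum_v(\p,\eps_v)\frac{x_v^2}{p_v}-\sum_{u<v}(\eps_u,\eps_v)\,p_up_v\Big(\frac{x_u}{p_u}-\frac{x_v}{p_v}\Big)^2.\qedhere \]
\end{proof}

\subsection{Duality}

For the rest of this section, $A=\sL^q$ and $F$ is its degree zero part. The standard bimodule resolution of $A$ gives a complex $P$ as above. The generators of $P_0$, $P_1$ and $P_2$ are indexed by $I$, by the generators of degree $0$, and by the generators of degree $-1$. The map $P_2\to P_1$ differentiates the relations. We first simplify this complex.

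Over $\Lambda$, each braid matrix factors as $B=U_-DU_+$ with $D=\operatorname{diag}(d_i)$ and $d_i=y_i$. A \emph{variation} $\delta$ with values in a bimodule $N$ is a choice of $\delta z\in e_uNe_v$ for each generator $z=e_uze_v$ among the $z_j,\alpha_{v,i},\alpha'_{v,i}$. The factorisation extends uniquely to the square-zero extension $\Lambda\oplus N$, and this defines $\delta U_\pm$ and $\delta d_i$.

By the chain rule, the derivative of $\d\xi_k$ is $\delta d_k-\delta y_k$ plus a bimodule combination of the $\delta d_j-\delta y_j$ with $j<k$. After a unitriangular change of basis of $P_2$, we can thus cancel each $\mu_b$ against the marked position of $b$.

To each pair $\alpha,\alpha'$ at $v$ we attach an auxiliary braid $\sigma_1^2$, with both positions marked and labelled $v$, and with $z_1=\alpha$, $z_2=\alpha'-\alpha^{-1}$. Its pivots are $\alpha\alpha'$ and $\alpha^{-1}\alpha'^{-1}$, and variations of $(\alpha,\alpha')$ correspond bijectively to those of $(z_1,z_2)$. Now $\Phi_v$ is the ordered product of the marked pivots labelled $v$, and $P$ has the following form.
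\begin{itemize}
\item $P_1$ has one generator for each crossing, including the auxiliary ones.
\item $P_2$ has one generator for each unmarked position $i$ and one for each $v\in I$.
\item The coboundary of a variation $\delta$ is $(\delta d_i,\ \delta\Phi_v\,\Phi_v^{-1})$.
\end{itemize}

For nodes, the self-duality of this complex is studied in \cite{KS}. The map $\omega$ below is modelled on the two-form of a fission space \cite{Bo}.

\begin{prop}\label{dual}
There is a natural isomorphism $H_2(N)\cong Z(N)$. Moreover, $H^1(N)=0$ whenever $H_1(N)=0$.
\end{prop}

\begin{proof}
Let $\delta$ be a $1$-cocycle and $\lambda=(\lambda_i,\lambda_v)$ a $2$-chain. For each position define $\lambda_i^-$ and
\[ \lambda_i^+=d_i^{-1}(\delta d_i+\lambda_i^-d_i) \]
as follows. At an unmarked position, $\lambda_i^-=\lambda_i$. For the first factor of $\Phi_v$, put $\lambda_i^-=\lambda_v$. For each later factor, let $\lambda_i^-$ be the $\lambda^+$ of the preceding one. Since $\delta$ is a cocycle and $\Phi_v=q_v$,
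\begin{equation}\label{closed}
\lambda_i^+=\lambda_i^-\text{ for unmarked }i,\qquad\lambda_i^+=\lambda_v\text{ for the last factor of }\Phi_v.
\end{equation}
For each braid, put $\lambda^-=\operatorname{diag}(\lambda_i^-)$ and
\[ T_j=U_-^{-1}B_{i_1}(z_1)\cdots B_{i_j}(z_j),\qquad Y_j=T_j^{-1}(\delta T_j+\lambda^-T_j). \]
As $T_0=U_-^{-1}$, the matrix $Y_0$ is lower triangular with diagonal entries $\lambda_i^-$. As $T_\ell=DU_+$, the matrix $Y_\ell$ is upper triangular with diagonal entries $\lambda_i^+$. With $i=i_j$ and $z=z_j$ we have $Y_{j-1}=B_i(z)Y_jB_i(z)^{-1}-\delta z\,E_{i,i+1}$. In rows and columns $i,i+1$, this says
\begin{equation}\label{block}
Y_j=\begin{pmatrix}a&\omega_j\\c&a'\end{pmatrix},\qquad
Y_{j-1}=\begin{pmatrix}a'+z\omega_j&c+za-a'z-z\omega_jz-\delta z\\ \omega_j&a-\omega_jz\end{pmatrix}.
\end{equation}
The entries $\omega_j$ form a $1$-chain $\omega(\delta,\lambda)$, which is linear in $(\delta,\lambda)$. It has three properties.

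\emph{(a) It is a cycle.} Follow the diagonal entries along the strands. By \eqref{block}, the boundary $\sum_j(z_j\omega_j-\omega_jz_j)$ equals $\sum_i(\lambda_i^--\lambda_i^+)$. This vanishes by \eqref{closed}.

\emph{(b) The chain $\omega(0,\lambda)$ is the boundary of $\lambda$.} Let $\delta'$ be the universal variation, with values in $P_1$, and let $\Tr$ denote the trace with values in $N\otimes_{\Lambda^e}P_1$. By the Leibniz rule, the boundary of $\lambda$ is the sum over all braids of $\Tr(\lambda^-\,\delta'D\,D^{-1})$. The diagonal part of $U_-^{-1}\,\delta'B\,B^{-1}U_-$ is $\delta'D\,D^{-1}$, and $B_i(z)^{-1}\delta'B_i(z)=\delta'z\,E_{i+1,i}$. Hence
\[ \Tr(\lambda^-\,\delta'D\,D^{-1})=\Tr(Y_0\,\delta'B\,B^{-1})=\sum_j\Tr(\omega_j\,\delta'z_j). \]

\emph{(c) If $\omega(\delta,\lambda)=0$, then every $\lambda_i^\pm$ labelled $v$ equals $\lambda_v$, and $\delta z=z\nu-\nu z$ for $\nu=\sum\lambda_v$.} By induction on $j$, every $Y_j$ is lower triangular. So $Y_\ell$ is diagonal. Descending induction in \eqref{block} then shows that every $Y_j$ is diagonal, that the diagonal entries are constant along strands, and that $\delta z=za-a'z$. A branch has only one marked position, so by \eqref{closed} all the $\lambda_i^\pm$ on a branch agree. Passing along the factors of $\Phi_v$ shows that they equal $\lambda_v$.

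By (b) and (c), a $2$-cycle is determined by an element $\nu$ which commutes with all $z_j$, hence with the pivots, hence with $\Lambda$. Conversely, a central $\nu$ makes all $Y_j$ diagonal and gives a $2$-cycle. This proves the first claim. If $H_1(N)=0$ and $\delta$ is a cocycle, then (a) and (b) provide $\lambda$ with $\omega(\delta,\lambda)=0$. By (c), $\delta$ is a coboundary.
\end{proof}

\subsection{Almost modules}

An \emph{almost module} is a finite dimensional $F$-module $V$ on which every $\d\xi_k$ and $\d\tau_v$ has rank at most one. Its dimension vector is $(\dim e_vV)_v$.

\begin{lem}\label{ineq}
Let $Q\ne0$ be a finite dimensional projective $\Lambda$-module with dimension vector $\p$. Then $(\p,\p)>0$, and there is a constant $c$ such that $(\p,\bd)\ge-c$ whenever $\bd$ is the dimension vector of an almost module.
\end{lem}

\begin{proof}
Put $R_i=P_i\otimes_\Lambda Q=\bigoplus_v(\Lambda e_v)^{a_{i,v}}$. For $u\ne v$, exactly $m_{uv}$ crossings lie in $e_uFe_v$, because the labels at the two ends of each braid agree. Counting the generators of $P$ gives $a_{0,v}-a_{1,v}+a_{2,v}=(\p,\eps_v)$.

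The complex $R_2\to R_1\to R_0\to Q\to0$ is exact and its terms are projective. Hence $R_0\oplus R_2\cong R_1\oplus Q\oplus G(Q)$. Applying $\Hom(-,Q)$ gives $(\p,\p)>0$.

The same splitting shows that the identity of $R_1$ factors through $R_0\oplus R_2$. Lift the two matrices of this factorisation to $F$. Their product differs from the identity by a fixed matrix with entries in the ideal of relations. On an almost module, this error has rank bounded by a constant $c$. So $\sum a_{1,v}d_v-c\le\sum(a_{0,v}+a_{2,v})d_v$.
\end{proof}

We construct almost modules from modules over the classical multiplicative preprojective algebra $\Lambda^{q}(\Gamma)$. These are representations of the double of $\Gamma$ in which all $1+aa^*$ are invertible and, at each $v$, the ordered product $\Psi_v$ of the factors $1+aa^*$ and $(1+a^*a)^{-1}$ equals $q_v$. Write $q^{\bd}=\prod q_v^{d_v}$, let $s_v$ be the simple reflections, and define $s_vq$ by $(s_vq)^{\bd}=q^{s_v\bd}$. By \cite[Thm.~1.7]{CBS}, if $q_v\ne1$ and there is no loop at $v$, the module categories of $\Lambda^q(\Gamma)$ and $\Lambda^{s_vq}(\Gamma)$ are equivalent by a functor acting as $s_v$ on dimension vectors.

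\begin{lem}\label{real}
For any graph without loops, every positive real root $\bd$ with $q^{\bd}=1$ is the dimension vector of a module over its multiplicative preprojective algebra with parameter $q$.
\end{lem}

\begin{proof}
This is clear for simple roots. Otherwise some $s_v\bd$ is a smaller positive root, and we use induction. If $q_v\ne1$, apply the equivalence above. If $q_v=1$, take a module of dimension $s_v\bd$ and add copies of the simple module at $v$.
\end{proof}

Let $I_0=\{v:\gamma_v=0\}$, and let $W$ be the group generated by the reflections $s_v(x)=x-(x,\eps_v)\eps_v$ for $v\in I_0$. These agree with the simple reflections of $\Gamma$. For $u\in I_0$, let $\Gamma_u$ be $\Gamma$ with a new vertex $\infty$ joined to $u$ by one edge, and extend the form accordingly.

\begin{prop}\label{exist}
Let $w\in W$.
\begin{enumerate}
\item If $u\notin I_0$, there is an almost module of dimension $Nw(\eps_u)$ for every $N\ge1$.
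\item If $u\in I_0$ and $w(\eps_\infty)=\eps_\infty+\bd$ for the graph $\Gamma_u$, there is an almost module of dimension $\bd$.
\end{enumerate}
\end{prop}

\begin{proof}
The first step is the matrix form of pinching crossings (cf.\ \cite{CN,GSW}). Fix vector spaces $V_v$. For a labelled word $\beta$, let $\mathcal D(\beta)$ be the set of invertible block diagonal $D$ such that $B=U_-DU_+$ for some choice of linear maps $z_j$. This set is unchanged by braid relations, since
\[ B_i(a)B_{i+1}(b)B_i(c)=B_{i+1}(c)B_i(b+ac)B_{i+1}(a). \]
For fixed unitriangular $U_\pm$ and invertible diagonal $E$, direct multiplication gives
\[ B_i(z)U_-=U_-'B_i(z'),\qquad U_+B_i(z)=B_i(z')U_+',\qquad B_i(z)E=E'B_i(z'). \]
In each case $z\mapsto z'$ is a bijection, and $E'$ is $E$ with two entries exchanged. Suppose now that $\beta=\beta'\beta^\circ\beta''$, where $\beta^\circ$ is either $\sigma_i$ with equal labels, or $\sigma_i^2$. Pushing the triangular factors of $\beta^\circ$ outwards, we find
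\begin{equation}\label{pinch}
\mathcal D(\beta)\supset E'\cdot\mathcal D(\beta'\beta'')\qquad\text{for every }E\in\mathcal D(\beta^\circ),
\end{equation}
where $E'$ is $E$ carried to the left along the strands of $\beta'$. For $\sigma_i$ we can take $E=\operatorname{diag}(x,-x^{-1})$ with $x$ any invertible map. For $\sigma_i^2$ we can take $E=\operatorname{diag}(1+aa^*,(1+a^*a)^{-1})$.

Remove the crossings with equal labels one at a time, from left to right. The remaining word is pure. If it is not empty, it is not reduced, so by Tits's theorem it contains some $\sigma_i^2$ after braid relations. Remove this square and repeat. The removed squares correspond to the edges of $\Gamma$. By \eqref{pinch}, we realise pivots $d_i$ which are fixed words in the factors $x$, $-x^{-1}$, $1+aa^*$, $(1+a^*a)^{-1}$, with each factor occurring once in total.

A change of basis on a strand multiplies the pivot at its left end on the left, and the pivot at its right end on the right by the inverse. Using these, we make the unmarked pivots equal to $1$. The marked pivot $\mu_b$ becomes the product of all the former pivots of $b$ in cyclic order. We obtain $F$-modules on which all $\d\xi_k$ vanish and $\prod\mu_b$ is a fixed ordered product of all the factors labelled $v$. Use this orientation and order to define $\Psi_v$. If all $x,\alpha,\alpha'$ at $v$ equal $1$, then $\Phi_v=(-1)^{m_v}\Psi_v$. Put $q'_v=(-1)^{m_v}q_v$.

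For (2), choose $q'_\infty$ so that $q'^{\,\eps_\infty+\bd}=1$, apply Lem.~\ref{real} to $\Gamma_u$, and forget the vertex $\infty$. As $V_\infty$ is a line, the relation at $u$ fails by rank at most one. The other relations hold.

For (1), the root $w(\eps_u)$ has coefficient $1$ at $u$. Change $q'_u$ so that Lem.~\ref{real} applies, and take $N$ copies of the resulting module. All relations hold except the one at $u$, where the edge factors are scalars. We claim that $\Phi_u$ can be made a fixed scalar times an arbitrary commutator in $GL_N$.

If $g_u>0$, use a pair $\alpha,\alpha'$. Otherwise $m_u-n_u+b_u>0$. A product of $m$ distinct simple transpositions of $n$ letters has $n-m$ cycles. So in one of the braids, the subbraid of strands labelled $u$ contains some generator twice. Let $x,x'$ be the corresponding variables, from left to right, and set the others equal to $1$. When these crossings were removed, no two strands labelled $u$ crossed to their left. Up to scalars, one pivot is therefore $xx'$ and another is $x^{-1}x'^{-1}$. Their product in either order is a commutator, which proves the claim.

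Finally, for any $\zeta\in\K^\times$, the commutator of $\operatorname{diag}(1,\zeta,\dots,\zeta^{N-1})$ with the cyclic shift differs from $\zeta$ in at most one entry.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{vanish}]
First let $R$ be a field. To prove vanishing we may take it algebraically closed. Suppose that $H^{<0}(\sL^q)\ne0$. By Prop.~\ref{dual} and Lem.~\ref{proj}, there is a module $Q$ as in Lem.~\ref{ineq}. We apply that lemma to the almost modules of Prop.~\ref{exist}. For $u\notin I_0$, letting $N\to\infty$ gives
\begin{equation}\label{imag}
(w^{-1}\p,\eps_u)\ge0\qquad\text{for all }w\in W.
\end{equation}
For $u\in I_0$, we get
\[ (w^{-1}\p)_u=-(w^{-1}\p,\eps_\infty)=-(\p,\eps_\infty+\bd)\le p_u+c. \]
The coordinates outside $I_0$ are $W$-invariant, so the orbit $W\p$ is bounded above.

Starting from $\p$, apply $s_v$ whenever $v\in I_0$ and the pairing with $\eps_v$ is negative. Each step increases a coordinate, so the process ends at some $\p'\ge\p$ with $(\p',\eps_v)\ge0$ for all $v\in I_0$. By \eqref{imag} the same holds for $v\notin I_0$. Since $(\p',\p')=(\p,\p)>0$, Lem.~\ref{vin} shows that $X$ is Dynkin. This contradiction proves $H^{<0}(\sL^q)=0$.

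By \eqref{top}, $P$ now resolves $\Lambda$. Applying Prop.~\ref{dual} to $N=\Lambda^e$ gives $\Ext^i_{\Lambda^e}(\Lambda,\Lambda^e)=0$ for $i=0,1$. The bimodule $\Ext^2_{\Lambda^e}(\Lambda,\Lambda^e)$ represents the functor $H_2$, and $\Lambda$ represents $Z$. So they are isomorphic, and $\Lambda$ is $2$-Calabi-Yau.

Finally, let $R_0=\Z[q_v^{\pm}]$ and let $C=\sL^q$ over $R_0$. This is a complex of free modules in degrees $\le0$. It suffices to show $H^{<0}(C\otimes M)=0$ for all $R_0$-modules $M$. Then $C$ is a free resolution of a flat module, and this survives any base change.

If the claim fails, it fails for some $M=R_0/\mathfrak p$ with $\mathfrak p$ prime. Choose $\mathfrak p$ maximal with this property. For $x\notin\mathfrak p$ the claim holds for $M/xM$, so $x$ acts injectively on $H^{<0}(C\otimes M)$. Thus this module embeds in the corresponding cohomology over the fraction field of $M$, which vanishes. This is a contradiction.
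\end{proof}

\section{Arbitrary Weinstein 4-manifolds}\label{s5}

Let $X$ be as in Thm.~\ref{split}, and let $A$ be a model in degrees $\le0$ for the endomorphism algebra of the cocores. We use the following known results.
\begin{itemize}
\item $\mathcal W(X)\simeq\Perf A$, and $A$ is smooth with $\RHom_{A^e}(A,A^e)\simeq A[-2]$ \cite{CDGG,Ga}. So modules with finite dimensional cohomology are perfect and satisfy graded symmetric Serre duality of dimension $2$ \cite[Sec.~4]{Ke}.
\item $A$ has a finitely generated semi-free model \cite{BEE,EN,EL}. So the Euler form $\chi$ on such modules factors through a lattice of finite rank.
\item In characteristic other than $2,3,5$, the zigzag algebra of an ADE diagram $\Delta$ is intrinsically formal \cite{LW}, and the algebra $\Lambda^1(\Delta)$ is isomorphic to the finite dimensional additive preprojective algebra \cite{Kap}.
\end{itemize}

\begin{proof}[Proof of Thm.~\ref{split}]
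Put $\Lambda=H^0(A)$. The complex $P=\Lambda\otimes_A^{\mathbf L}\Lambda$ is perfect over $\Lambda^e$, has cohomology in degrees $\le0$, and has dual $P[-2]$. So it is represented by three projective bimodules, and $H_2(N)\cong H^0(N)=Z(N)$ naturally.

Suppose that $H^{<0}(A)\ne0$. By Lem.~\ref{proj}, some finite dimensional simple module $S$ has a finite dimensional projective cover $Q=\Lambda e$. Join two finite dimensional simple modules when $\Ext^1$ between them is non-zero, and let $\mathcal S$ be the connected component of $S$.

\emph{Step 1: $\mathcal S$ is an ADE diagram.} The composition factors of the indecomposable module $Q$ lie in $\mathcal S$. For $S'\in\mathcal S$ we have $\Ext^1_A(Q,S')=\Ext^1_\Lambda(Q,S')=0$. Hence $\chi(Q,S')\ge0$, and likewise $\chi(Q,Q)>0$. By Serre duality, $\chi$ is symmetric, $\chi(S',S'')=2\delta_{S'S''}-\dim\Ext^1(S',S'')$, and $\Ext^1(S',S')$ is symplectic. Lem.~\ref{vin} shows that $\mathcal S$ is an ADE diagram $\Delta$.

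\emph{Step 2: every member of $\mathcal S$ has a finite dimensional projective cover.} Consider $R_\bullet=P\otimes_\Lambda S$. After removing a contractible summand, $R_0=Q$. The dual complex $\Hom_\Lambda(R_\bullet,\Lambda)$ has top cohomology $S^*$, by the self-duality of $P$. The module $e\Lambda$ maps onto $S^*$ and has local endomorphism ring $e\Lambda e$, so it is a projective cover of $S^*$. After removing another contractible summand, $R_2=Q$ as well.

Since $R_\bullet$ is exact in the middle, the projective module $R_1$ is finite dimensional, with composition factors in $\mathcal S$. It maps onto every neighbour of $S$. The claim follows by connectedness.

\emph{Step 3: $A$ splits.} Let $\Lambda_1$ be the image of $\Lambda$ acting on the sum of these projective covers. Its finite dimensional modules are those with composition factors in $\mathcal S$, and it is projective as a left $\Lambda$-module. A simple submodule $T\subset Q$ embeds in $\Lambda$. Applying Lem.~\ref{proj} and Step 2 to $A^{op}$ and $T^*$ shows that $\Lambda_1$ is also projective as a right module. So the kernel of $\Lambda\to\Lambda_1$ is generated by an idempotent on each side. These two idempotents coincide and are central. Call this element $f'$, and put $f=1-f'$.

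By Step 2, $f'\Lambda\otimes^{\mathbf L}_AM=0$ for $M\in\mathcal S$, and hence for all $\Lambda_1$-modules $M$. It also vanishes for the summand $Af$ of $A$ in the derived category. Suppose that $f'H^{-j}(A)f\ne0$, with $j$ minimal. The cohomology of $Af$ in degrees above $-j$ consists of $\Lambda_1$-modules, so $f'\Lambda\otimes^{\mathbf L}_A\tau_{\le-j}(Af)=0$. But its cohomology in degree $-j$ is $f'H^{-j}(A)f$, a contradiction. Thus $f'H^*(A)f=0$, and symmetrically $fH^*(A)f'=0$. Therefore $A\simeq A_1\times A'$ with $H^0(A_1)=\Lambda_1$.

\emph{Step 4: $\Perf A_1\simeq\mathcal W(X_\Delta)$.} Each $H^{-j}(A_1)$ is finite dimensional. Indeed, if $\tau_{>-j}A_1$ has finite dimensional cohomology, then it is perfect. So is $\tau_{\le-j}A_1$, whose top cohomology is then finitely generated over $\Lambda_1$.

Let $S_1$ be the sum of the members of $\mathcal S$, and let $E=\RHom_{A_1}(S_1,S_1)$. The map
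\[ M\to\RHom_E(\RHom_{A_1}(M,S_1),S_1) \]
is an isomorphism for $M=S_1$, hence for $M=\tau_{>-j}A_1$. As $\RHom(\tau_{\le-j}A_1,S_1)$ lies in degrees $\ge j$, passing to the limit gives $A_1\simeq\RHom_E(S_1,S_1)$. As an $E$-module, $S_1$ is a sum of the simple modules, each occurring at least once. So $E$ determines $\Perf A_1$.

By Serre duality, $H^*(E)$ is the zigzag algebra of the tree $\Delta$. By intrinsic formality, $\Perf A_1$ depends only on $\Delta$. The same argument applies to the endomorphism algebra of the cocores of $X_\Delta$, whose zeroth cohomology is $\Lambda^1(\Delta)$. This proves the claim.

The factor $A'$ is again smooth, $2$-Calabi-Yau and in degrees $\le0$, so we may repeat. Simple modules from different factors are $\chi$-orthogonal, and those we split off have $\chi(S,S)=2$. Since $\chi$ has finite rank, the process stops. The remaining factor has no cohomology in negative degrees, and we take $\Lambda_0$ to be its zeroth cohomology.
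\end{proof}

\end{document}
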